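\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bU}{\mathbb U}
\newcommand{\bV}{\mathbb V}
\newcommand{\bD}{\mathbf D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\DM}{\mathrm{DM}_{Nis}^{eff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[The range of existence of universal regular homomorphisms]{The range of existence of universal regular homomorphisms on motivic cohomology}
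\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kohrita proved that the algebraic part of $H^m_c(X,\Z(n))$ has a universal regular homomorphism if $m\leq n+2.$ We prove existence, in any characteristic, unless both $n$ and $m-n$ lie between $3$ and $\dim X-1.$ Over $\C,$ we show that Kohrita's bound is optimal up to an additive constant in every weight $n\geq3$: existence fails for all $m\geq n+7.$ In particular, for every $i,$ it fails for higher Chow groups $CH^n(X,i)$ of smooth projective schemes. Our range of existence is exactly optimal in weights at most $4,$ and in all weights for motivic cohomology without supports.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and let $A$ be an object of the category $\DM(k)$ of integral effective motives. Put $\Gamma(A)=\Hom(\Z,A).$ A morphism $Z\colon M(T)\to A,$ with $T$ smooth, connected and quasi-projective, has a value $Z_t\in\Gamma(A)$ at each $t\in T(k).$ The differences $Z_t-Z_{t_0}$ form the algebraic part $\Gamma_{alg}(A).$ A homomorphism $\phi\colon\Gamma_{alg}(A)\to S(k)$ to a semi-abelian variety is {\bf regular} if all the maps $t\mapsto\phi(Z_t-Z_{t_0})$ are morphisms. It is {\bf universal} if it is initial among regular homomorphisms. These definitions are Kohrita's \cite{Ko} and extend those of Samuel \cite{Sa} for Chow groups.

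For a scheme $X$ and $n\geq0,$ we write
\[H_c^{m,n}(X)=\Gamma(\underline{\Hom}(M^c(X),\Z(n)[m])),\qquad H^{m,n}(X)=\Gamma(\underline{\Hom}(M(X),\Z(n)[m])),\]
and mark the algebraic parts by a subscript. If $X$ is smooth and projective, both groups are $CH^n(X,2n-m).$ The main theorem of \cite{Ko} gives a universal regular homomorphism for $H_c^{m,n}(X)_{alg}$ when $m\leq n+2.$ We enlarge this range, and then bound how far it can be enlarged.

\begin{thm}[Theorem~\ref{thm: existence}]\label{thm: intro 1}
Let $k$ be algebraically closed and let $\dim X\leq d.$ There is a universal regular homomorphism for $H_c^{m,n}(X)_{alg}$ except possibly when
\begin{equation}\label{eq: box}
3\leq n\leq d-1\quad\text{and}\quad 3\leq m-n\leq d-1.
\end{equation}
In characteristic zero, the same holds for $H^{m,n}(X)_{alg}.$
\end{thm}

\begin{thm}[Subsection~\ref{subsection: non-existence}]\label{thm: intro 2}
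Let $k=\C,$ $n\geq3$ and $m\geq n+3.$
\begin{enumerate}[\rm(i)]
\item If $m\geq n+7,$ there is a smooth quasi-projective scheme $X,$ projective if $m\leq2n,$ such that $H_c^{m,n}(X)_{alg}$ has no universal regular homomorphism.
\item If $m\geq2n-1,$ there is such an $X$ of dimension $\max(n,m-n)+1.$
\item In all cases there is a quasi-projective scheme $X$ of dimension $\max(n,m-n)+1,$ smooth if $m\leq 2n,$ such that $H^{m,n}(X)_{alg}$ has no universal regular homomorphism.
\end{enumerate}
\end{thm}

Theorem~\ref{thm: intro 1} covers all degrees in weights $n\leq2$ and all bidegrees in dimension at most three. By (iii), condition \eqref{eq: box} describes exactly the triples $(m,n,d)$ for which existence can fail for $H^{m,n}.$ By (ii), the same is true for $H_c^{m,n}$ if $m\geq2n-1,$ if $n\leq4,$ or if $d\leq5.$ By (i), in no weight $n\geq3$ can Kohrita's bound be raised by more than four. We do not reach the complete answer for compact supports: the bidegrees
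\[n+3\leq m\leq\min(n+6,\,2n-2)\]
remain undecided. We also make no claim of non-existence in positive characteristic.

The case $(m,n)=(4,2)$ of Kohrita's theorem, for smooth projective $X,$ is due to Murre \cite{Mu}; see \cite{ACMV} for versions over a base. In the \'etale topology no restriction on the indices is needed, by Geisser \cite{Ge} and Kahn \cite[Appendix]{Ko}. These proofs bound the torsion of the group in question. Such bounds fail in general, by the work of Schoen \cite{Sc1,Sc2}, Totaro \cite{To} and Alexandrou--Zhou \cite{AZ}, but infinite torsion does not by itself rule out a universal regular homomorphism. Ottem and Suzuki \cite{OS} showed that the Abel--Jacobi map in codimension three can fail to be universal by an isogeny. Our proof of Theorem~\ref{thm: intro 1} combines Kohrita's argument with weight decompositions in the sense of Bondarko \cite{Bo}.

The main content of Theorem~\ref{thm: intro 2} lies in the range $m<2n$ of (i) and (ii). The rest follows by taking products from one example in $CH^3,$ which appears at the first step of the method. Such products do not reach higher Chow groups of projective schemes. As in \cite{Sc1}, we multiply a variety by a curve with transcendental moduli. We then map onto arbitrarily high powers of its Jacobian. The maps are obtained by integrating motivic classes over chains of vanishing tori, which resemble Manin's modular symbols. These chains lift with degree one to all ramified covers of the base, so no denominators appear. For (i), we do this twice, using cycles of Griffiths \cite{Gr} and Clemens \cite{Cl}, and then raise the simplicial degree by a third degeneration.

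\medskip
{\it Convention.} Schemes are separated and of finite type over a field. Curves are connected. The dual of a vector space and the Betti cohomology of a scheme over a subfield of $\C$ have their usual meanings.

\section{Universal regular homomorphisms}

We use the following facts from \cite[Lemma 2.9, Proposition 2.14, Corollary 2.19]{Ko}.
\begin{enumerate}
\item[(R1)] Families over smooth curves suffice to define $\Gamma_{alg}(A).$
\item[(R2)] The image of a regular homomorphism is a semi-abelian subvariety.
\item[(R3)] A universal regular homomorphism exists if and only if the targets of surjective regular homomorphisms have bounded dimension.
\end{enumerate}
For a smooth curve $D,$ the degree zero part $H_0(D)^0$ of $\Gamma(M(D))$ is the group of points of the Serre Albanese variety $Alb^0_D$ (\cite[Theorem 3.4.2]{Voe}). Hence, if $\phi$ satisfies the regularity condition for $Z\colon M(D)\to A,$ then $\phi\circ Z_*$ is a homomorphism of algebraic groups on $Alb_D^0.$

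\subsection{Curves and change of field}

\begin{lem}\label{lem: curves}
In characteristic zero, a homomorphism $\phi\colon\Gamma_{alg}(A)\to S(k)$ is regular if it satisfies the regularity condition for all smooth curves.
\end{lem}

\begin{proof}
Let $Z\colon M(T)\to A$ be any family. The surjection $alb\colon H_0(T)^0\to Alb_T^0(k)$ is injective on torsion by \cite[Theorem 1.1]{SS}. Given finitely many smooth curves $D_i\to T,$ put $G=\prod Alb^0_{D_i}$ and let $u\colon G(k)\to H_0(T)^0$ be the induced map. Both $alb\circ u$ and $\phi Z_*u$ are algebraic. The torsion points of $\ker(alb\circ u)$ are dense in it and are killed by $u.$ So $\phi Z_*u$ vanishes on this kernel.

Every element of $H_0(T)^0$ comes from a smooth curve, so we can choose the $D_i$ with $alb\circ u$ surjective. Then $\phi Z_*u=f\circ alb\circ u$ for a unique homomorphism $f\colon Alb_T^0\to S.$ Adding more curves does not change $f.$ Therefore $\phi Z_*=f\circ alb.$
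\end{proof}

\begin{lem}\label{lem: base change}
Let $k\subset\C$ and let $X$ be smooth and projective over $k.$ A surjective regular homomorphism $\phi\colon H^{m,n}(X)_{alg}\to S(k)$ extends to a surjective regular homomorphism $H^{m,n}(X_\C)_{alg}\to S(\C).$
\end{lem}

\begin{proof}
Since $S(k)$ is divisible, $\phi$ extends to $H^{m,n}(X).$ Sending $Z$ to $t\mapsto\phi(Z_t)$ gives homomorphisms $H^{m,n}(X\times T)\to S(T),$ natural in the smooth quasi-projective $k$-scheme $T.$ Both sides turn cofiltered limits with affine transition maps into colimits. So these homomorphisms extend naturally to smooth quasi-projective $\C$-schemes $T.$ The value at $\Spec\C$ is regular on the algebraic part by naturality. The image of the algebraic part contains the dense subgroup $S(k),$ and (R2) applies.
\end{proof}

\subsection{An existence criterion}

Fix a prime $l\neq\operatorname{char}k$ and write $A/l^r=A\otimes\Z/l^r.$ Let $\Lambda_r(A)\subset\Gamma(A/l^r[-1])$ be generated by the images of $\Gamma(M(D)/l^r[-1]),$ for all smooth curves $D$ and all morphisms $M(D)\to A.$

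\begin{prop}\label{prop: criterion}
If there is a constant $c$ with $|\Lambda_r(A)|\leq c^r$ for all $r,$ then $\Gamma_{alg}(A)$ has a universal regular homomorphism.
\end{prop}

\begin{proof}
Let $\phi\colon\Gamma_{alg}(A)\to S(k)$ be regular and surjective. By (R1), finitely many families over curves $D_i$ give a surjection $f\colon G=\prod Alb^0_{D_i}\to S.$ The index of $f(G[l^r])$ in $S[l^r]$ is bounded independently of $r.$ The Bockstein map $\partial$ sends $\Gamma(M(D)/l^r[-1])$ onto $Alb_D^0[l^r],$ so $f(G[l^r])\subset\phi(\partial\Lambda_r(A)).$ As $|S[l^r]|\geq l^{r\dim S},$ we get $l^{\dim S}\leq c.$ Now apply (R3).
\end{proof}

\subsection{The existence theorem}

In this subsection we work mostly with $\Z_{(l)}$-coefficients. A {\bf $d$-cell} is a motive $M(Y)(a)[a+c]$ with $Y$ smooth and projective, $a,c\geq0$ and $\dim Y+a+c\leq d.$ Let $\mathcal M_d$ be the closure of the class of $d$-cells under extensions and direct summands. Note that $\mathcal M_{d-1}[1]\subset\mathcal M_d.$

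\begin{lem}\label{lem: cells}
If $\dim X\leq d,$ then $M^c(X)\in\mathcal M_d.$ In characteristic zero, also $M(X)\in\mathcal M_d.$
\end{lem}

\begin{proof}
We may assume $X$ reduced, and use induction on $d.$ For $M^c$ we follow the proof of \cite[Theorem 3.17]{Ko}. By localization (\cite[Proposition 5.3.5]{Ke}), we may replace $X$ by the components of a dense open subscheme. By Gabber's theorem (\cite[Expos\'e X]{ILO}), we may then assume that $X$ has a finite flat cover $U$ of degree prime to $l$ which is open and dense in a smooth projective scheme $Y.$ Now $M^c(X)$ is a summand of $M^c(U),$ which is an extension of $M^c(Y\setminus U)[1]$ by $M(Y).$

Suppose the characteristic is zero. If $X$ is smooth and quasi-projective, choose a projective compactification with simple normal crossing boundary. By the Gysin triangles, $M(X)$ is an iterated extension of the $M(Y)(a)[a],$ where $Y$ is an intersection of $a\geq0$ boundary components. In general, choose a proper birational map $X'\to X$ with $X'$ smooth and quasi-projective. It restricts to an isomorphism $X'\setminus W'\to X\setminus W$ for closed subschemes $W',W$ of dimension less than $d.$ Then $M(X)$ is an extension of $M(W')[1]$ by $M(W)\oplus M(X').$
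\end{proof}

\begin{thm}\label{thm: existence}
Let $M\in\DM(k)$ be a motive whose localization at $l$ lies in $\mathcal M_d.$ If \eqref{eq: box} does not hold, then the algebraic part of $\Gamma(\underline{\Hom}(M,\Z(n)[m]))$ has a universal regular homomorphism.
\end{thm}

\begin{proof}
For a $d$-cell $L=M(Y)(a)[a+c],$ put $n'=n-a$ and $m'=m-a-c.$ Call $L$ low if $m'>2n',$ that is, if $c-a<m-2n.$ Call it high otherwise. For $L$ low and $T$ smooth, cancellation gives
\begin{equation}\label{eq: low}
\Hom(L\otimes M(T),\Z_{(l)}(n)[m])=H^{m'}(Y\times T,\Z_{(l)}(n'))=0.
\end{equation}
For $L$ high, we claim that
\begin{equation}\label{eq: high}
\Hom(L,\Z/l(n)[m-1])=H^{m'-1}(Y,\Z/l(n'))
\end{equation}
is finite. By the Beilinson--Lichtenbaum theorem \cite{HW}, $\Z/l(n')=\tau_{\leq n'}R\alpha_*\mu_l^{\otimes n'}$ on the Zariski site of $Y,$ where $\alpha$ is the change of topology. So \eqref{eq: high} injects into \'etale cohomology if $m'\leq n'+2$ or $n'\geq\dim Y.$ Otherwise
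\[3\leq m'-n'\leq n'\leq\dim Y-1.\]
Since $n=n'+a$ and $m-n=m'-n'+c,$ this would imply \eqref{eq: box}. The claim follows.

Let $\mathcal L$ and $\mathcal H$ be the extension closures of the low and the high cells. If $L$ is low and $L'$ is high, duality identifies $\Hom(L,L'[1])$ with a sum of groups $H^{2s+e}(W,\Z_{(l)}(s))$ with $W$ smooth and $e>0.$ Thus $\Hom(\mathcal L,\mathcal H[1])=0.$ Write $\mathcal L*\mathcal H$ for the class of $M'$ that fit in a distinguished triangle $L\to M'\to H$ with $L\in\mathcal L$ and $H\in\mathcal H.$ The vanishing gives $\mathcal H*\mathcal L\subset\mathcal L*\mathcal H.$ As $*$ is associative, $\mathcal L*\mathcal H$ is closed under extensions, and hence so is the class of summands of its objects. So the localization of $M$ is a summand of an $M'$ as above.

By \eqref{eq: low}, every morphism $M\otimes M(D)\to\Z_{(l)}(n)[m]$ factors through $H\otimes M(D).$ Localization at $l$ does not change cohomology with $\Z/l^r$-coefficients. Hence the subgroup
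\[\Lambda_r(\underline{\Hom}(M,\Z(n)[m]))\subset\Hom(M,\Z/l^r(n)[m-1])\]
lies in the image of $\Hom(H,\Z/l^r(n)[m-1]).$ The last group is finite for $r=1,$ say of order $c_0.$ By d\'evissage its order is at most $c_0^r$ for every $r.$ Proposition~\ref{prop: criterion} finishes the proof.
\end{proof}

\section{Betti relations}

From now on, $K$ and its decorated variants are {\em countable} algebraically closed subfields of $\C,$ and schemes are quasi-projective.

\subsection{Definitions}

For a $K$-scheme $S,$ let $\bD(S)$ be the stable $\infty$-category of constructible integral motives over $S,$ that is, of constructible modules over the motivic Eilenberg--MacLane spectrum. We use the six operations, base change, purity and continuity for these categories, and the dualizability of all objects of $\bD(K)$ (\cite{CD}). The Betti realization $B$ sends $\bD(S)$ to complexes of sheaves on $S(\C)$ that are constructible for a stratification defined over $K.$ It commutes with pullbacks, direct images and tensor products (\cite{Ay}; for modules, one checks this on the free modules, which generate). We fix an isomorphism $B\Z(1)\cong\Z.$

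Write $h(S,\cF)\in\bD(K)$ for the direct image of $\cF\in\bD(S),$ and $h(S)=h(S,\Z).$ Pullbacks are omitted from the notation. For smooth $S$ we have $\Gamma(h(S)(n)[m])=H^{m,n}(S).$

Fix a smooth {\em projective} curve $P$ over $\bar\Q$ and a smooth projective family of curves $\pi\colon\cC\to P$ with a section, such that $\bU=R^1\pi_*\Z$ is non-zero and $\bU_\C$ is irreducible under every finite index subgroup of $\pi_1(P).$ Such families exist in genus $3.$ Indeed, the moduli space with level $3$ structure has boundary of codimension two in its Satake compactification (see \cite[Chapter 2]{HM}). A general complete intersection curve avoids the boundary, and by the Lefschetz theorem its monodromy has finite index in $Sp_6(\Z).$ A finite base change provides the section.

The section gives a decomposition $\pi_*\Z=\Z\oplus\cU\oplus\Z(-1)[-2],$ with $\cU$ dualizable and $B\cU=\bU[-1].$ For a smooth $K$-scheme $T$ with any morphism to $P,$ put $U(T)=h(T,\cU).$ It is a summand of $h(\cC_T),$ and
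\[H^2(BU(T))=H^1(T,\bU).\]
Let $\cN_e(K)$ be the extension closure of the objects
\[U(T)(-a)[-a-c],\qquad a,c\geq0,\quad\dim T+c\leq e.\]
Let $\cN(K)$ be the triangulated subcategory generated by all the $\cN_e(K).$ The schemes $\cC_T$ and $T$ have the same motivic cohomology in weights at most zero. Therefore
\begin{equation}\label{eq: weight zero}
\Gamma(N)=0\quad\text{for all }N\in\cN(K).
\end{equation}

\begin{defn}
A {\bf Betti relation} of degree $r$ for $A\in\bD(K)$ is a subfunctor $\Theta,$ with values in abelian groups, of the functor
\[\bD(K)\ni N\longmapsto\Gamma(A\otimes N)\times H^r(BN).\]
We write $x\sim\eta$ for $(x,\eta)\in\Theta(N).$ We call $\Theta$ {\bf total} (resp., {\bf single-valued}) at $N$ if $\Theta(N)\to\Gamma(A\otimes N)$ is surjective (resp., injective). We call it {\bf good} if $r=2$ and it is total on $\cN_2(K)$ and single-valued on $\cN_1(K).$

A morphism $u\colon\Z(s)[r]\to A$ has {\bf multiplier} $\mu\in\Z$ if $(u\otimes 1)y\sim\mu\,By$ for all $N\in\bD(\bar\Q)$ and all $y\in\Gamma(\Z(s)[r]\otimes N)$ defined over $\bar\Q.$
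\end{defn}

The graph of $B$ is a Betti relation of degree $m$ for $\Z(n)[m].$ It is total and single-valued everywhere, and the identity has multiplier $1.$ A good relation for $A$ pulls back to a good relation along any morphism $A'\to A.$

\subsection{Regular homomorphisms}

Let $k\subset\C$ be an algebraic closure of $K(P).$ Let $\cJ\to P$ be the relative Jacobian of $\cC,$ and let $C$ and $J$ be the fibres of $\cC$ and $\cJ$ over $k.$ A point $a\in\cJ(T)$ defines a line bundle on $\cC_T$ trivialized along the section. Write $[a]\in\Gamma(U(T)(1)[2])$ for its class and $\kappa(a)=B[a]\in H^1(T,\bU).$

\begin{prop}\label{prop: regular}
Let $Y$ be smooth and projective over $K.$ Suppose that for every $g$ there are good relations $\Theta_1,\dots,\Theta_g$ for $h(Y)(n)[m]$ and classes $u_1,\dots,u_g\in H^{m-2,n-1}(Y)$ such that $u_\beta$ has multiplier $\mu_{\alpha\beta}$ for $\Theta_\alpha$ and $\det(\mu_{\alpha\beta})\neq0.$ Then $H^{m,n}(Y_\C\times C_\C)_{alg}$ has no universal regular homomorphism.
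\end{prop}

\begin{proof}
Put $X=Y_k\times C$ and write $\Spec k$ as the limit of affine curves $S$ \'etale over $P_K.$ Since $U(S)\in\cN_1(K),$ a good relation $\Theta$ defines a homomorphism
\[\theta\colon H^{m,n}(X)=\varinjlim H^{m,n}(Y\times\cC_S)\longrightarrow\varinjlim H^1(S,\bU),\]
where we first project to the summand given by $\cU.$

The map $\kappa\colon J(k)\to\varinjlim H^1(S,\bU)$ is injective. Indeed, if $\kappa(a)$ vanishes on $S,$ the Kummer sequence shows that $a$ is divisible by every integer in $\cJ(S_\C).$ This group is finitely generated by the Lang--N\'eron theorem, because $H^0(S,\bU)=0.$

Let $T$ be a smooth curve over $k$ and let $Z\in H^{m,n}(X\times T).$ Spread both out to a family $\cT\to S$ that has a section and is the complement of disjoint sections in a smooth projective family $\bar\cT.$ As $U(\cT)\in\cN_2(K),$ there is an $\eta\in H^1(\cT,\bU)$ related to the $\cU$-component of $Z.$ By functoriality, $\theta(Z_t)=t^*\eta$ for every $t\in T(k).$ Consider the Leray sequence
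\[0\longrightarrow H^1(S,\bU)\longrightarrow H^1(\cT,\bU)\longrightarrow\Hom_S(H_1(\cT/S),\bU),\]
and let $\bar\eta$ be the image of $\eta.$ The loops around the punctures span a constant local system. Hence $\bar\eta$ kills them and factors through $H_1(\bar\cT/S).$

Identify $\bU$ with $H_1(\cJ/P).$ By the theorem of the fixed part (\cite[4.1]{De}), the Hodge components of $\bar\eta$ are flat. The components of types $(1,-1)$ and $(-1,1)$ each have image in a single Hodge summand of $\bU_\C,$ so they vanish by irreducibility. Thus $\bar\eta$ comes from a homomorphism from the Jacobian of $\bar\cT$ to $\cJ_S$ (\cite[4.4.3]{De}). By rigidity of homomorphisms, this is defined over $K.$ We obtain $f\in\cJ(\cT)$ such that $\eta-\kappa(f)$ comes from $S.$ Consequently
\[\theta(Z_t-Z_{t_0})=\kappa(f(t)-f(t_0)).\]
By (R1), $\phi=\kappa^{-1}\theta$ is a well-defined homomorphism $H^{m,n}(X)_{alg}\to J(k).$ It is regular by Lemma~\ref{lem: curves}.

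Let $\phi_\alpha$ be attached to $\Theta_\alpha,$ and let $k_0\subset k$ be the algebraic closure of $\bar\Q(P).$ For $a\in J(k_0),$ the class $u_\beta\times[a]$ lies in the algebraic part and $\phi_\alpha(u_\beta\times[a])=\mu_{\alpha\beta}a.$ So the image of $(\phi_1,\dots,\phi_g)$ contains $J(k_0)^g,$ and it equals $J(k)^g$ by (R2). We conclude by Lemma~\ref{lem: base change} and (R3).
\end{proof}

\subsection{Specialization}\label{subsection: specialization}

Let $\Sigma$ be a smooth curve over $K,$ let $v\in\Sigma(K),$ and let $\cG\to\Sigma$ be a smooth morphism. Choose $b\in\Sigma(\C)\setminus\Sigma(K)$ and let $K'\subset\C$ be the algebraic closure of $K(b).$ We regard $\cG_b$ as a $K'$-scheme.

A {\bf level} is a connected affine \'etale $K$-scheme $S\to\Sigma\setminus v$ with a lift of $b.$ Let $\iota\colon S\to\bar S$ be the inclusion into the normalization of $\Sigma$ in $K(S).$ The limit of all levels is $\Spec K'.$ By continuity, every $N\in\bD(K')$ has a model $\cF\in\bD(S)$ at some level. Morphisms, and equalities between them, also descend to sufficiently high levels. For $A\in\bD(K)$ we have
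\[\Gamma(A\otimes h(\cG_b)\otimes N)=\varinjlim_S\Gamma(A\otimes h(\cG_S,\cF)).\]

By a {\bf path} we mean a continuous map $p\colon[0,1]\to\Sigma(\C)$ from $b$ to $v$ such that $p([0,1))$ avoids the countable set $\Sigma(K).$ At every level, it lifts uniquely to a path in $\bar S(\C)$ from $b$ to a point $v_p$ over $v.$ Put
\[L_p=v_p^*\iota_*\cF\in\bD(K).\]
Smooth base change and restriction to the fibre over $v_p$ give
\[sp_p\colon h(\cG_S,\cF)=h(\cG_{\bar S},\iota_*\cF)\longrightarrow h(\cG_v)\otimes L_p.\]
The complex $p^*\iota_*B\cF$ is locally constant on $[0,1),$ so its sections over $[0,1]$ agree with its stalk $BL_p$ at $1.$ Restriction to $0$ gives
\[\rho_p\colon BL_p\longrightarrow BN.\]
Both maps are natural in $\cF$ and in the level.

The next lemma is where we need $P$ to be projective.

\begin{lem}\label{lem: link}
If $N\in\cN_e(K'),$ then $L_p\in\cN_e(K)$ at all sufficiently high levels. If $N\in\cN(K'),$ then $L_p$ and $h(\cG_S,\cF)$ lie in $\cN(K)$ at all sufficiently high levels.
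\end{lem}

\begin{proof}
By exactness and continuity, it suffices to treat $N=U(T)$ with $\dim T\leq e.$ Spread $T\to P$ out to a smooth morphism $f\colon\cT\to S$ with a map $\cT\to P,$ and take $\cF=f_*\cU.$ This description persists at higher levels. Then $h(\cG_S,\cF)=U(\cG_S\times_S\cT).$

Choose a dense open immersion $\iota'\colon\cT\to\bar\cT$ with $\bar\cT$ smooth over $K$ and projective over $\bar S,$ such that the boundary has simple normal crossings and the map to $P$ extends. Since $\cU$ is dualizable on $\bar\cT,$ proper base change gives
\[L_p=h(\bar\cT_{v_p},\cU\otimes\iota'_*\Z).\]
By purity, $\iota'_*\Z$ is an iterated extension of the $\Z_D(-a)[-a],$ where $D$ is a component of an intersection of $a\geq0$ boundary components. The reduced scheme $D\cap\bar\cT_{v_p}$ has dimension at most $e.$ It is either $D$ or a simple normal crossing divisor in $D.$ By Mayer--Vietoris for closed covers, its constant sheaf is an iterated extension of objects $\Z_{D'}[-c]$ with $D'$ smooth, $c\geq0$ and $\dim D'+c\leq e.$ So $L_p$ is an iterated extension of the $U(D')(-a)[-a-c].$
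\end{proof}

\begin{prop}\label{prop: specialization}
Let $A\in\bD(K).$ A good relation $\Theta$ for $A\otimes h(\cG_v)$ induces a good relation $\Theta'$ for $A\otimes h(\cG_b)$ over $K'.$ If the restriction to $\cG_v$ of a morphism $u\colon\Z(s)[2]\to A\otimes h(\cG)$ has multiplier $\mu,$ then so does its restriction to $\cG_b.$
\end{prop}

\begin{proof}
Fix a path $p.$ Declare $x\sim\rho_p\eta$ whenever $x$ comes from some $x_S\in\Gamma(A\otimes h(\cG_S,\cF))$ with $(sp_p\,x_S,\eta)\in\Theta(L_p).$ The pairs so obtained form a subgroup that increases with the level, and the union is functorial in $N.$ It is total on $\cN_2(K')$ by Lemma~\ref{lem: link}. If $N\in\cN_1(K')$ and $x=0,$ pass to a level at which $x_S=0$ and $L_p\in\cN_1(K).$ There $\eta=0,$ so $\Theta'$ is single-valued at $N.$

If $N$ is defined over $\bar\Q,$ take the constant model. The unit $\Z\to\iota_*\Z$ gives a map $N\to L_p$ whose realization is a section of $\rho_p.$ Since $u$ is defined on all of $\cG,$ the class $sp_p((u\otimes1)y)$ is the image of $(u|_{\cG_v}\otimes1)y$ under this map. This proves the last claim.
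\end{proof}

\subsection{Vanishing tori}

We call $\cG\to\Sigma$ a {\bf degeneration} of dimension $d$ if, in addition, it is projective of relative dimension $d$ over $\Sigma\setminus v$ and an open subscheme $\Gm^d\subset\cG_v$ is given. Put $Y=\cG_b.$ For each path $p,$ choose a continuous map
\[\psi_p\colon(S^1)^d\times[0,1]\longrightarrow\cG(\C)\]
over $p$ that ends at the compact torus of $\Gm^d.$ This is possible since $\cG\to\Sigma$ is a submersion, proper away from $v.$ The map $\psi_p$ lifts compatibly to all $\cG_{\bar S}(\C).$ Let $\gamma_p$ be the $d$-cycle on $Y(\C)$ at which it starts.

\begin{defn}
A {\bf symbol} $\sigma$ is a finite integral combination $\sum n_pp$ of paths, together with an integral singular chain $\Delta$ on $Y(\C)$ such that $\partial\Delta=\sum n_p\gamma_p.$
\end{defn}

Compose $sp_p$ with the projection $h(\cG_v)\to h(\Gm^d)\to\Z(-d)[-d]$ and call the result $\tau_p.$ Define $E(\cF)\in\bD(K)$ by the fibre sequence
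\begin{equation}\label{eq: fibre}
E(\cF)\longrightarrow h(\cG_S,\cF)\xrightarrow{(\tau_p)}\bigoplus_pL_p(-d)[-d],
\end{equation}
where $p$ runs over the paths of $\sigma.$

Pulling back along $\psi_p$ and integrating over $(S^1)^d$ gives a map
\[Bh(\cG_S,\cF)\longrightarrow R\Gamma([0,1],p^*\iota_*B\cF)[-d].\]
Its value at $1$ is $B\tau_p.$ Its value at $0$ is restriction to $Bh(Y)\otimes BN$ followed by evaluation on $\gamma_p.$ This identifies $\sum n_p\rho_p\circ B\tau_p$ with evaluation on $\partial\Delta,$ and evaluation on $\Delta$ is a null-homotopy of that map. We thus obtain a map from the cofibre $BE(\cF)[1]$ of $(B\tau_p)$ to $BN[-d],$ that is, a map
\[I_\sigma\colon BE(\cF)\longrightarrow BN[-d-1].\]
Since $\psi_p$ and $\Delta$ do not depend on $\cF$ or $S,$ it is natural in $\cF$ and in the level.

Let $\Theta$ be a Betti relation of degree $r$ for $A\in\bD(K).$ Declare $x\sim I_\sigma\eta$ whenever $x\in\Gamma(A\otimes h(Y)\otimes N)$ is the image of some $\tilde x,$ at some level, with $(\tilde x,\eta)\in\Theta(E(\cF)).$ As in Proposition~\ref{prop: specialization}, this is a Betti relation $\Theta^\sigma$ over $K'$ for $A\otimes h(Y).$ Its degree is $r-d-1.$

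\begin{prop}\label{prop: symbol}
Suppose $\Theta$ is total and single-valued on $\cN(K).$
\begin{enumerate}[\rm(i)]
\item If $A=\Z(d)[m],$ then $\Theta^\sigma$ is total and single-valued on $\cN(K').$
\item If $A=h(W)(n)[2n]$ with $W$ smooth, and $d\geq3,$ then $\Theta^\sigma$ is total on $\cN_2(K')$ and single-valued on $\cN_1(K').$
\end{enumerate}
\end{prop}

\begin{proof}
Let $N\in\cN(K').$ At high levels $E(\cF)\in\cN(K)$ by Lemma~\ref{lem: link}, so each $\tilde x$ is related to exactly one $\eta.$ Put
\[G_\epsilon=\bigoplus_p\Gamma(A\otimes L_p(-d)[-d-\epsilon]).\]
By \eqref{eq: fibre}, lifts $\tilde x$ exist if $G_0=0,$ and they are unique if $G_1=0.$ Hence $\Theta^\sigma$ is total (resp., single-valued) at $N$ if $G_0$ (resp., $G_1$) vanishes at all high levels.

In case (i), both groups vanish by \eqref{eq: weight zero}. In case (ii), let $N\in\cN_e(K').$ By Lemma~\ref{lem: link}, $G_\epsilon$ vanishes if all the groups
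\[H^{2n-a-c-d-\epsilon}(W\times\cC_T,\Z(n-a-d)),\qquad a\geq0,\quad 0\leq c\leq e,\]
with $T$ smooth do. If $e+\epsilon\leq2,$ then $c+\epsilon<a+d.$ So the degree exceeds twice the weight, and these groups are zero.
\end{proof}

Now let $z\in H^{d+1,j}(Y)$ with $j<d.$ For $\cF=\Z$ we have $L_p=\Z\oplus\Z(-1)[-1].$ Motivic cohomology vanishes in negative weights, so $\tau_p(z)$ has an essentially unique null-homotopy. Hence a model of $z$ lifts uniquely to $\tilde z\colon\Z(-j)[-d-1]\to E(\Z).$ We put
\[\lambda_\sigma(z)=I_\sigma\circ B\tilde z\in\Z.\]
This is additive in $z$ and independent of the level.

\begin{lem}\label{lem: multiplier}
If $u\colon\Z(s)[r]\to A$ has multiplier $\mu$ for $\Theta,$ then $u\otimes z$ has multiplier $\pm\mu\lambda_\sigma(z)$ for $\Theta^\sigma.$ The sign depends only on the degrees.
\end{lem}

\begin{proof}
For the constant model $\cF$ of $N\in\bD(\bar\Q),$ we have $E(\cF)=E(\Z)\otimes N,$ compatibly with $I_\sigma.$ Take the relation $(u\otimes1)y\sim\mu\,By$ at $N(-j)[-d-1],$ push it forward along $\tilde z\otimes1,$ and apply $I_\sigma.$
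\end{proof}

The classes of the $\gamma_p$ span a monodromy-stable subspace of $H_d(Y,\Q).$ Let $\bV$ be the local system dual to it. A class $z\in H^{d+1,j}(\cG_S)$ whose rational Betti class vanishes on $Y$ has, by the Leray sequence, an invariant $\delta z\in H^1(S,\bV).$ The {\bf rank in weight $j$} of the degeneration is the supremum, over all levels, of the dimension of the span of these invariants.

\begin{lem}\label{lem: detection}
If $j<d$ and $\delta z_1,\dots,\delta z_g$ are linearly independent, there are symbols $\sigma_1,\dots,\sigma_g$ with $\det(\lambda_{\sigma_\alpha}(z_\beta))\neq0.$
\end{lem}

\begin{proof}
Let $z$ be an integral combination of the $z_\beta$ killed by every $\lambda_\sigma.$ It suffices to show that $\delta z=0.$ We use rational coefficients. Choose a null-homotopy $e$ of $Bz|_Y.$ For each path $p,$ the map $\rho_pB\tau_p(z)\colon\Q[-d-1]\to\Q[-d]$ then has two null-homotopies. One is the realization of the motivic one, and the other comes from $e$ and $\psi_p.$ They differ by a number $\nu(p)\in\Q.$ By the definition of $I_\sigma,$ we have $\lambda_\sigma(z)=\sum n_p\nu(p).$

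Every linear relation among the classes of the $\gamma_p$ has a multiple that underlies a symbol. So $\nu(p)=\langle\xi,\gamma_p\rangle$ for some $\xi\in H^d(Y,\Q).$ After changing $e$ by $\xi,$ we have $\nu=0.$

The pair $(Bz,e)$ is a class in $H^{d+1}(\cG_S,Y).$ It defines a cocycle $c\colon\pi_1(S,b)\to H^d(Y,\Q)$ that lifts $\delta z$: one evaluates the class on the chain swept out by transporting a $d$-cycle around a loop. Let $\ell$ be a loop at $b$ in $S(\C)$ avoiding $S(K)$; every homotopy class contains one. The lifts of $\ell p$ and $p$ have the same final segment. Hence $\nu(\ell p)-\nu(p)$ is the value of $(Bz,e)$ on the chain swept out over $\ell,$ which is $\pm\langle c(\ell),\gamma_{\ell p}\rangle.$ As $p$ varies, the $\gamma_{\ell p}$ span the dual of $\bV_b.$ So $c$ has zero image in $\bV_b.$
\end{proof}

\section{The case of complex varieties}

\subsection{Three degenerations}

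Let $Q\subset\PP^9$ be a smooth quadric over $\bar\Q.$ Let $z'\in CH^4(Q)$ be the difference of two $4$-planes from the two rulings.

\begin{lem}\label{lem: hypersurfaces}
There is a field $K_0$ over which the following degenerations exist, with the stated properties over every $K\supset K_0.$
\begin{enumerate}[\rm(i)]
\item A degeneration of quintic threefolds, of infinite rank in weight $2.$
\item A degeneration of dimension $7,$ formed by sections of $Q$ by hypersurfaces of degree $8,$ with $\delta z'\neq0.$
\end{enumerate}
\end{lem}

\begin{proof}
Let $(W,d)$ be $(\PP^4,3)$ or $(Q,7).$ In both cases we are considering the system $|-K_W|.$ The variety $W$ has a standard chart $\A^{d+1}$ whose coordinates $x_i$ are linear forms divided by a fixed one. Let $v$ be the member with affine equation $x_1\cdots x_{d+1}=0.$ Its smooth locus has the open subscheme $\{x_1=0,\ x_2\cdots x_{d+1}\neq0\}=\Gm^d.$

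Take a general complete intersection curve of large degree in $|-K_W|$ through $v$ and a very general point $s.$ Remove the singular members other than $v$ to get $\Sigma.$ By the theorems of Bertini and Lefschetz, $\Sigma$ is smooth and connected, and $\pi_1(\Sigma\setminus v)$ surjects onto the fundamental group of the space of smooth members. Let $\cG$ be the locus where the universal member is smooth over $\Sigma.$ Choose $K_0$ so that these data are defined over it in both cases.

If $f_t$ is the affine equation of the member $t,$ the residue of $dx_1\cdots dx_{d+1}/f_t$ is a holomorphic $d$-form on $\cG_t.$ Its integral over the torus given by $\psi_p$ tends to $\pm(2\pi i)^d$ as $t\to v.$ So $\gamma_p\neq0$ in $H_d(Y,\Q).$ Since $H^d(W)=0,$ the monodromy on $H^d(Y,\Q)$ is irreducible and contains non-trivial transvections (\cite[Chapter 3]{Voi}). Hence $\bV_b=H^d(Y,\Q),$ and $H^0(S,\bV)=0$ at every level.

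(i) On the very general quintic $\cG_s,$ the Abel--Jacobi images of homologically trivial one-cycles have infinite rank (\cite{Cl}), and algebraically trivial cycles have image zero (\cite{Gr}). So for every $g$ there are $g$ such cycles defined over $\overline{\Q(s)}$ with independent images. They spread out over an \'etale neighbourhood of $s$ in $|-K_W|.$ We get cycles on some $\cG_S$ whose normal functions are independent. If an integral combination $z$ of them has $\delta z=0,$ the associated admissible variation of mixed Hodge structure splits as a rational local system. Since $H^0(S,\bV)=0,$ it splits as a variation by the theorem of the fixed part (\cite{SZ}). So the normal function of $z$ is torsion, and the combination is trivial.

(ii) This is Griffiths's argument (\cite{Gr}, \cite[Section 8.2]{Voi}). The class of $z'$ is primitive and non-zero, so it vanishes on smooth members. Suppose $\delta z'=0.$ By the surjectivity on fundamental groups, the invariant vanishes on the whole space of smooth members, hence on an affine open part of a Lefschetz pencil. The class of $z'$ is then supported on finitely many members of the pencil. Each has $H_8(-,\Q)=\Q,$ because the vanishing cycles are non-zero. So the class of $z'$ is a multiple of that of a linear section, a contradiction.
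\end{proof}

The next cycles have the kind of boundary studied by Mellit \cite{Me}. The vanishing of Chow groups in the proof is in essence Belorousski's result for $\mathcal M_{1,5}$ (\cite{Be}).

\begin{lem}\label{lem: elliptic}
There is a degeneration of dimension $4$ of infinite rank in weight $3.$
\end{lem}

\begin{proof}
Let $\cE\to R\subset\A^5$ be the family of smooth Weierstrass cubics
\[y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6.\]
Regard the fibre power $\cE^4$ as the space of tuples $(q_0,\dots,q_4)$ modulo translation, normalized by $q_0=0.$ The group $\mathfrak S_5$ acts on it. Put $\varepsilon=\sum_{\tau\in\mathfrak S_5}\operatorname{sgn}(\tau)\tau,$ and let $O\subset\cE^4$ be the locus where the $q_i$ are distinct. By Riemann--Roch, $q_1,\dots,q_4$ then impose independent conditions on the span of $1,x,y,x^2,xy.$ So $O$ is open in an affine line bundle over an open subscheme of $\A^8,$ and $CH^3(O)=0.$ Each component of $\cE^4\setminus O$ is fixed pointwise by a transposition. Therefore $\varepsilon\,CH^3(\cE^4)=0.$

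For a prime $D>3,$ let $R_D\subset R$ be the smooth divisor on which the $j$-invariant equals $j(\sqrt{-D}).$ \'Etale locally on $R_D$ there are two endomorphisms $\pm\alpha$ with square $-D.$ Let $Z_D$ be the codimension two cycle on $\cE^4|_{R_D}$ that is the sum of the loci
\[\{(q,\alpha q,q',\alpha q')\}\quad\text{and}\quad\{(q,-\alpha q,q',-\alpha q')\}.\]
By localization, $\varepsilon Z_D$ is the residue of a class $z_D\in H^{5,3}(\cE^4|_{R\setminus R_D}).$ For weight reasons, the rational Betti class of $z_D$ vanishes on the fibres.

Restrict to the Legendre family $y^2=x(x-1)(x-t)$ over $\Sigma=\A^1\setminus\{1\},$ with $v=0.$ Let $\cG$ be the fourth fibre power of its relative smooth locus. Then $\cG_v=\Gm^4,$ and each $\gamma_p$ has the form $\omega^{\times4}$ with $\omega$ a non-zero class in $H_1$ of the elliptic curve. The curve $\Sigma\setminus v$ meets $R_D$ transversally. On a small loop around an intersection point, $\delta z_D$ is the image in $\bV$ of the class of $\varepsilon Z_D.$ As $\mathfrak S_5$ acts on $\omega^{\times4}$ by the sign,
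\[\langle\varepsilon Z_D,\omega^{\times4}\rangle=\pm240\,(\omega\cdot\alpha\omega)^2\neq0.\]
The divisors $R_D$ are pairwise disjoint. So any finite set of the $\delta z_D$ is linearly independent.
\end{proof}

\subsection{Raising the simplicial degree}

Let $Y'\subset Q_K$ be a smooth section defined by a form $F$ of degree $8.$ Let $H$ be a linear form that defines a smooth hyperplane section of $Q.$ For $i\geq1,$ consider the hypersurface
\begin{equation}\label{eq: pencil}
F\,\xi_1\cdots\xi_i=t\,H^8\,(1-\xi_1)^2\cdots(1-\xi_i)^2
\end{equation}
in $Q\times\Gm^i\times\A^1.$ Let $\cG$ be the locus where it is smooth over $\Sigma=\A^1,$ and let $v=0.$ Then $\cG_v=Y'\times\Gm^i.$ Put
\[\zeta=z'\cup\{\xi_1,\dots,\xi_i\}\in H^{8+i,4+i}(\cG).\]
The construction is modelled on the tempered symbols of \cite{DK}. For other uses of degeneration to move between simplicial degrees, see \cite{dA}.

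\begin{lem}\label{lem: extension}
The restriction of $\zeta$ to $\cG_b$ extends to a class $z''$ on a smooth projective compactification $Y''$ of $\cG_b.$
\end{lem}

\begin{proof}
Choose $Y''$ with a morphism to $Q\times(\PP^1)^i$ extending the inclusion of $\cG_b.$ The two $4$-planes cut $3$-planes on the seven-dimensional quadric $\{H=0\},$ and these are rationally equivalent. So $z'$ lifts to the cohomology of the fibre $\cK_0\in\bD(Q)$ of $\Z\to\Z_{\{H=0\}}.$ Similarly, $\{\xi\}$ lifts to the cohomology of the fibre $\cK_1\in\bD(\PP^1)$ of $\iota_*\Z\to\Z_{\{1\}},$ where $\iota\colon\Gm\to\PP^1$ is the inclusion. The product of these lifts gives a class on $Y''$ with coefficients in the pullback $\cK$ of $\cK_0\boxtimes\cK_1^{\boxtimes i}.$

Let $O\subset Y''$ be the open subscheme where $H\neq0$ and all $\xi_a\neq1.$ The restriction of $\cK$ to the complement of $O$ is zero. The multihomogeneous form of \eqref{eq: pencil} shows that no $\xi_a$ equals $0$ or $\infty$ on $O,$ because $t\neq0.$ So $\cK|_O=\Z,$ and $\cK$ is the extension by zero of $\Z_O.$ Let $z''$ be the image of our class under the counit $\cK\to\Z.$ Over $\cG_b,$ the counit agrees with the product of the maps $\cK_0\to\Z$ and $\cK_1|_{\Gm}\to\Z,$ since a map out of $\cK$ is determined by its restriction to $O.$ Hence $z''$ restricts to $\zeta.$
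\end{proof}

\subsection{The non-existence of universal regular homomorphisms}\label{subsection: non-existence}

\begin{thm}\label{thm: examples}
For each of the triples
\[(m,n,\dim X)=(6,3,4),\qquad(7,4,5),\qquad(14+i,\,7+i,\,11+i)\quad(i\geq1),\]
there is a smooth projective $\C$-scheme $X$ such that $H^{m,n}(X)_{alg}$ has no universal regular homomorphism.
\end{thm}

\begin{proof}
We verify the hypothesis of Proposition~\ref{prop: regular}. Fix $g$; the schemes below do not depend on it.

For the first two triples, take the degeneration of dimension $d=3$ from Lemma~\ref{lem: hypersurfaces}, or that of dimension $d=4$ from Lemma~\ref{lem: elliptic}. By Lemma~\ref{lem: detection}, there are classes $z_1,\dots,z_g\in H^{d+1,d-1}(Y)$ and symbols $\sigma_1,\dots,\sigma_g$ with $\det(\lambda_{\sigma_\alpha}(z_\beta))\neq0.$ Let $\Theta$ be the graph of $B$ for $\Z(d)[d+3].$ By Proposition~\ref{prop: symbol}(i), the $\Theta^{\sigma_\alpha}$ are good relations for $h(Y)(d)[d+3].$ By Lemma~\ref{lem: multiplier}, the matrix of multipliers of the $z_\beta$ is non-singular.

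For the remaining triples, we make three successive extensions $K_0\subset K_1\subset K_2\subset K_3$ as in Subsection~\ref{subsection: specialization}.

First take the degeneration of Lemma~\ref{lem: hypersurfaces}(ii) over $K_0.$ Let $Y'$ be its fibre over $K_1.$ By Lemma~\ref{lem: detection}, there is a symbol $\sigma'$ with $\lambda'=\lambda_{\sigma'}(z')\neq0.$ Apply $\sigma'$ to the graph of $B$ for $\Z(7)[14].$ We get a relation $\Theta$ of degree $6$ for $h(Y')(7)[14].$ It is total and single-valued on $\cN(K_1)$ by Proposition~\ref{prop: symbol}(i), and $z'$ has multiplier $\pm\lambda'.$

Next take the quintic degeneration over $K_1.$ Let $Y$ be its fibre over $K_2,$ and choose $z_\beta$ and $\sigma_\alpha$ as above. The relations $\Theta^{\sigma_\alpha}$ for $h(Y'\times Y)(7)[14]$ have degree $2.$ They are good by Proposition~\ref{prop: symbol}(ii). The class $z'\times z_\beta$ has multiplier $\pm\lambda'\lambda_{\sigma_\alpha}(z_\beta).$

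Finally take the family $\cG$ of \eqref{eq: pencil} over $K_2.$ Pull the $\Theta^{\sigma_\alpha}$ back along the projection
\[h(Y'\times\Gm^i\times Y)(7+i)[14+i]\longrightarrow h(Y'\times Y)(7)[14],\]
which sends $\zeta|_{\cG_v}\times z_\beta$ to $z'\times z_\beta.$ Proposition~\ref{prop: specialization} turns them into good relations over $K_3$ for $h(\cG_b\times Y)(7+i)[14+i].$ Pull these back along the restriction $h(Y'')\to h(\cG_b).$ We obtain good relations for $h(Y''\times Y)(7+i)[14+i].$ By Lemma~\ref{lem: extension}, the classes
\[z''\times z_\beta\in H^{12+i,6+i}(Y''\times Y)\]
have the non-singular matrix of multipliers $\pm\lambda'(\lambda_{\sigma_\alpha}(z_\beta)).$ So $X=Y''_\C\times Y_\C\times C_\C$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: intro 2}]
If a direct summand of $A$ has no universal regular homomorphism, then neither does $A,$ by (R3). Now $M(\PP^e)$ has the summand $\Z(e)[2e],$ $M^c(\Gm)$ has the summand $\Z[1],$ and $M(\Gm)$ has the summand $\Z(1)[1].$ The motive of an affine nodal cubic $D$ has the summand $\Z[1].$ Write $X_{m,n}$ for the schemes of Theorem~\ref{thm: examples}.

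For (i) and (ii), take
\[X=\begin{cases}
X_{6,3}\times\PP^{n-3}\times\Gm^{m-2n}&\text{if }m\geq2n,\\
X_{7,4}\times\PP^{n-4}&\text{if }m=2n-1,\\
X_{14+i,7+i}\times\PP^{m-n-7}&\text{if }i=2n-m\geq2\text{ and }m\geq n+7.
\end{cases}\]
In the second line, $n\geq4$ because $m\geq n+3.$ For (iii), take $X_{6,3}\times\PP^{m-n-3}\times\Gm^{2n-m}$ if $m\leq2n,$ and $X_{6,3}\times\PP^{n-3}\times D^{m-2n}$ if $m>2n.$ The dimensions are as stated.
\end{proof}

\end{document}
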